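\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Improved Probabilistic Bounds and Matching Lower Bounds
for the Star Discrepancy in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D^*(N,d)$ be the smallest star discrepancy of $N$ points in dimension $d$,
and put $\kappa=\ln N/\ln(2+d/\ln N)$. We prove that for all $N\ge\max\{d,2\}$
the ratio of $D^*(N,d)$ and $\sqrt{d/N}$ lies between $ce^{-C\kappa}$ and
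$Ce^{-c\kappa}$, with absolute constants $c,C>0$. Thus the bound $C\sqrt{d/N}$ of
Heinrich, Novak, Wasilkowski and Wo\'zniakowski has the right order exactly when
$N$ is polynomial in $d$. In particular, the inverse of the star discrepancy is of
order $d\eps^{-2}$ for $d^{-A}\le\eps\le\eps_0$ and every fixed $A$. For
$\ln d\,\ln\ln d\ll\ln N\ll d$ the ratio equals $2^{-(1/2+o(1))\kappa}$. The upper
bounds come from a new two-stage random sample.

We also sharpen the probabilistic bounds of Gnewuch and Hebbinghaus for Monte Carlo
and Latin hypercube samples. This gives $D^*(N,d)\le1.53\sqrt{d/N}$ for all $N$ and
$d$, where the best constant so far was $2.3463$.
\end{abstract}

\section{Introduction}

The worst-case error of an equal-weight quadrature on the unit cube is controlled,
through the Koksma--Hlawka inequality, by the \emph{star discrepancy} of its nodes.
For a multiset $P$ of $N$ points in $[0,1)^d$ this is
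\[
D_N^*(P):=\sup_{y\in[0,1]^d}\Big|\frac{|P\cap[0,y)|}{N}-\lambda([0,y))\Big|,
\]
where $[0,y)=\prod_j[0,y_j)$ and $\lambda$ is Lebesgue measure. We write $D^*(N,d)$
for the infimum over all $P$. The \emph{inverse of the star discrepancy}
$N^*(\eps,d)$ is the least $N$ with $D^*(N,d)\le\eps$.

The classical estimates of order $(\ln N)^{d-1}/N$ become useful only when $N$ is
exponentially large in $d$. Heinrich, Novak, Wasilkowski and
Wo\'zniakowski~\cite{HNWW01} showed that for all $N$ and $d$
\begin{equation}\label{hnww}
D^*(N,d)\le C\sqrt{d/N},
\end{equation}
and Aistleitner~\cite{Ais11} made the constant explicit. Gnewuch and
Hebbinghaus~\cite[Theorem~4.4]{GH21} proved that a class of negatively dependent
samples $X$ satisfies
\begin{equation}\label{gh}
\PP\big(D_N^*(X)\le c\sqrt{d/N}\,\big)\ge1-e^{-(1.6741c^2-10.7042-\rho)d}.
\end{equation}
Here $\rho=0$ for Monte Carlo samples and $\rho=1$ for Latin hypercube samples. This
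yields $C=2.5287$ in \eqref{hnww}. The constant was then lowered to $2.4968$
in~\cite{GPW21}, to $2.4632$ in~\cite{Wei26}, and to $2.3463$ by Suzuki~\cite{Suz26}.

For these two kinds of samples the rate $\sqrt{d/N}$ is sharp~\cite{Doe14,DDG18}.
Much less is known for arbitrary point sets. Hinrichs~\cite{Hin04} proved
$N^*(\eps,d)\ge cd\eps^{-1}$ for $\eps\le\eps_0$. Recently Dick~\cite{Dic26} proved
$N^*(\eps,d)\ge c_\alpha\eps^{-2}$ for $d$ of order $\eps^{-\alpha}$, $0<\alpha<1$,
which shows that the exponent $2$ of $\eps^{-1}$ is optimal. These bounds miss the
upper bound $Cd\eps^{-2}$ by the factors $\eps^{-1}$ and $d$, respectively. We
consider two questions that have remained open.
\begin{itemize}
\item[(Q1)] How does $D^*(N,d)$ depend on $N$ and $d$ jointly? This goes back to
Heinrich~\cite{Hei03}; see also Problem (P3) in~\cite{GH21} and \cite{Dic26}.
\item[(Q2)] Can a random construction do better than \eqref{hnww} in high dimension?
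This is the first part of Problem (R3) in~\cite{GH21}.
\end{itemize}
Both answers involve the quantity
\[
\kappa=\kappa(N,d):=\frac{\ln N}{\ln(2+d/\ln N)},\qquad N\ge2,
\]
which is close to $A$ if $N=d^A$ and $d$ is large. Our main result,
Theorem~\ref{main}, states that
\begin{equation}\label{twosided}
c\,e^{-C\kappa}\sqrt{\frac dN}\le D^*(N,d)\le C\,e^{-c\kappa}\sqrt{\frac dN}
\qquad\text{for all }N\ge\max\{d,2\}.
\end{equation}
So no point set beats \eqref{hnww} by more than a constant factor while $N$ is
polynomial in $d$, and \eqref{hnww} has the wrong order as soon as $N$ is
superpolynomial. For $\ln d\,\ln\ln d\ll\ln N\ll d$ we also find the constant in the
exponent:
\[
D^*(N,d)=2^{-(1/2+o(1))\kappa}\sqrt{d/N}.
\]
Remark~\ref{open} lists what is left undecided.

The paper is organized as follows. Section~\ref{tools} collects known inequalities.
In Section~\ref{mc} we improve both numerical constants of \eqref{gh} for Monte Carlo
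and (padded) Latin hypercube samples, and obtain $C=1.53$ in \eqref{hnww}. We replace
chaining by reverse martingales. These are a standard tool in dimension one, see,
e.g., \cite{Ree24}, and applying Doob's inequality one coordinate at a time is
Cairoli's idea~\cite{Cai70}.

In Section~\ref{corr} we add to a Monte Carlo sample a few points that cancel its
error on a space of Haar functions. This is an equal-weight version of control
variates, and we analyze it by the dyadic chaining of~\cite{Ais11}. The fact that
boxes are largely determined by interactions between few coordinates also underlies
\cite{EGLNV98,DP26}.

Section~\ref{low} contains the lower bounds. As in~\cite{Dic26}, we use one threshold
per coordinate. This turns the points into the edges of a hypergraph, and the bound
$\sqrt{d/N}$ corresponds to known bounds for uniform
hypergraphs~\cite{ES72,BS06,RT24}. The additional difficulty here is that edges of
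all sizes occur, so that their contributions might cancel. Our passage to minimal
heavy sets is modeled on the use of spread families in~\cite{ALWZ21}.
Section~\ref{order} combines the results.

Throughout, $[n]=\{1,\dots,n\}$ and $z^S=\prod_{i\in S}z_i$. Unless they are
parameters of a statement, $c$ and $C$ denote positive absolute constants that may
change from line to line. We use freely that $D^*(N,d)$ is nondecreasing in $d$ and
that $D^*(N,d)\ge D^*(N,1)=1/(2N)$.

\section{Exponential Inequalities and Further Tools}\label{tools}

\begin{theorem}[Bernstein's inequality, see \cite{BLM13}]\label{bern}
Let $Y_1,\dots,Y_n$ be independent and centered, with $|Y_i|\le b$ and
$\sum_i\E Y_i^2\le v$. Then $\PP(|\sum_iY_i|>\sqrt{2vu}+bu)\le2e^{-u}$ for all $u>0$.
\end{theorem}

Random variables $T_1,\dots,T_N$ with values in $\{0,1\}$ are \emph{negatively
dependent} if $\PP(T_n=s\text{ for all }n\in S)\le\prod_{n\in S}\PP(T_n=s)$ for all
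$S\subseteq[N]$ and $s\in\{0,1\}$. From now on $\alpha:=1.7123<2-\ln(4/3)$.

\begin{lemma}\label{hoeff}
Let $T_1,\dots,T_N$ be negatively dependent with common mean $v\in(0,1)$, and let
$\overline T$ be their average. For $u>0$ and either sign,
\[
\inf_{\theta>0}e^{-\theta u}\,\E e^{\pm\theta(\overline T-v)}
\le\exp\Big(-Nu^2\big(\alpha+\tfrac13\ln(1/v)\big)\Big).
\]
\end{lemma}

\begin{proof}
Expand $\prod_n(1+(e^{\theta/N}-1)T_n)$, and the same product with $1-T_n$ in place
of $T_n$. This shows that the expectation is at most its value for independent
variables. For these, the proof of \cite[Theorem~1]{Hoe63} bounds the infimum by
$e^{-Nu^2g}$, where, with $w=1-2v$, the number $g$ is one of
\[
\frac1{1-2v}\ln\frac{1-v}v=\sum_{i\ge0}\frac{2w^{2i}}{2i+1}
\qquad\text{and}\qquad\frac1{2v(1-v)}=\sum_{i\ge0}2w^{2i}.
\]
In both cases $g\ge2+\frac23\sum_{i\ge1}w^{2i}/i=2-\frac23\ln(4v(1-v))$. Now use
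$4v(1-v)\le(4/3)^{3/2}\sqrt v$.
\end{proof}

A finite set $\Gamma\subset[0,1]^d$ containing $0$ is a \emph{$\delta$-cover} if for
every $y\in[0,1]^d$ there are $a,b\in\Gamma$ with $a\le y\le b$ and
$\lambda([0,b)\setminus[0,a))\le\delta$. Restricting the supremum in $D_N^*$ to
$\Gamma$ lowers it by at most $\delta$.

\begin{theorem}[{\cite[Theorem~1.15]{Gne08}}]\label{cover}
For $0<\delta\le1$ there is a $\delta$-cover with at most
$1+(2e)^d(\delta^{-1}+1)^d$ elements.
\end{theorem}

Let $z_1,\dots,z_n\in\{0,1\}$ be independent with $\PP(z_i=0)=q\le1/2$. The products
$\chi_T=\prod_{i\in T}(z_i-1+q)/\sqrt{q(1-q)}$ form an orthonormal basis. We write
$H^{=k}$ for the projection of a function $H$ onto the span of the $\chi_T$ with
$|T|=k$.

\begin{theorem}[Hypercontractivity, {\cite[Chapters~9 and 10]{OD14}}]\label{hyper}
Let $l\ge2$ be an integer.
\begin{itemize}
\item[\rm(a)] A polynomial $Q$ of degree at most $t$ in independent uniform signs
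satisfies $\|Q\|_l\le l^{t/2}\|Q\|_2$.
\item[\rm(b)] With $r=2l/(l+1)$ and $\rho=q^{1/(2l)}\sqrt{(l-1)/(l+1)}$ we have
$\|H^{=k}\|_2\le\rho^{-k}\|H\|_r$.
\end{itemize}
\end{theorem}

A \emph{transversal} of disjoint sets is a subset of their union that has exactly one
element in each of them.

\begin{theorem}[Bohnenblust and Hille \cite{BH31}]\label{bh}
For every $l$ there is a constant $C_l$ with the following property. If real numbers
$h_A$ are indexed by the transversals $A$ of $l$ disjoint finite sets and
$r=2l/(l+1)$, then
\[
\Big(\sum_A|h_A|^r\Big)^{1/r}\le C_l\max_{\xi_i=\pm1}\Big|\sum_Ah_A\xi^A\Big|.
\]
\end{theorem}

\section{Monte Carlo and Latin Hypercube Samples}\label{mc}

\begin{definition}
Let $0\le d'\le d$. Take independent uniform variables $U_{n,j}\in[0,1)$ and uniform
permutations $\pi_j$ of $[N]$. Put $X_{n,j}=(\pi_j(n)-1+U_{n,j})/N$ for $j\le d'$ and
$X_{n,j}=U_{n,j}$ for $j>d'$. We call $X=(X_n)_{n\in[N]}$ a \emph{sample with $d'$
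Latin coordinates}.
\end{definition}

This is a Monte Carlo sample for $d'=0$, a Latin hypercube sample for $d'=d$, and a
padded Latin hypercube sample otherwise. In all cases the variables
$\1_{[0,a)}(X_n)$, $n\in[N]$, are negatively dependent for every $a$, by
\cite[Theorem~3.6]{GH21}.

\begin{theorem}\label{explicit}
Let $d\ge2$ and let $X$ be a sample with $d'$ Latin coordinates. For every $c>0$,
\[
\PP\Big(D_N^*(X)\le c\sqrt{\frac dN}+\frac{d'}N\Big)\ge1-e^{-(1.7123\,c^2-4)d}.
\]
\end{theorem}

Taking $c=1.53$ and $d'=0$, and recalling $D^*(N,1)=1/(2N)$, we obtain the following.

\begin{corollary}\label{const}
For all $N$, $d$ and $\eps>0$,
\[
D^*(N,d)\le1.53\sqrt{d/N}\qquad\text{and}\qquad
N^*(\eps,d)\le\lceil2.341\,d\eps^{-2}\rceil.
\]
\end{corollary}

\begin{remark}
The bound in Theorem~\ref{explicit} is trivial unless $\sqrt{d/N}\le1/c$, so it
implies $D_N^*(X)\le(c+1/c)\sqrt{d/N}$. Hence for Latin hypercube samples, padded or
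not, \eqref{gh} holds with $1.7123c^2-8.2$ in place of $1.6741c^2-11.7042$. The
constant $2.6442$ of \cite[Corollary~4.5]{GH21} drops to $2.19$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{explicit}]
We may assume $\alpha c^2\ge4$. Put
\[
v(y)=\prod_jy_j,\qquad F_N(y)=\frac{|X\cap[0,y)|}N,\qquad R(y)=\frac{F_N(y)}{v(y)}-1.
\]
Let $Y_j=\{1/N,2/N,\dots,1\}$ for $j\le d'$, let $Y_j=(0,1]\cap\mathbb Q$ for $j>d'$,
and let $Y=\prod_jY_j$. Rounding the Latin coordinates up or down gives
$D_N^*(X)\le\sup_{y\in Y}|F_N(y)-v(y)|+d'/N$.

Fix $a\in(0,1)^d$ and put $Y_j(a)=\{a_j\}\cup(Y_j\cap[a_j,1])$. Let
$\mathcal G_{j,t}$ be the $\sigma$-algebra generated by all $X_{n,i}$ with $i\ne j$
and all $\max\{X_{n,j},t\}$. It decreases in $t$. For $t\in Y_j$, given
$\mathcal G_{j,t}$, each $X_{n,j}$ that lies below $t$ is uniform on $[0,t)$. So if
the other coordinates of $y$ are fixed, $R(y)$ is a reverse martingale in
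$y_j\in Y_j(a)$.

For $\theta\in\R$ and $0\le j\le d$ let $M_j$ be the supremum of
$\theta R(y_1,\dots,y_j,a_{j+1},\dots,a_d)$ over $y_i\in Y_i(a)$, $i\le j$. Taking the
supremum over $y_1,\dots,y_{j-1}$ only, we get a bounded reverse submartingale in
$y_j$. It ends in $M_{j-1}$ and has supremum $M_j$. Doob's $L^p$ inequality, applied
to the exponential of $1/p$ times this process, gives
$\E e^{M_j}\le(p/(p-1))^p\,\E e^{M_{j-1}}$. Letting $p\to\infty$ we get
$\E e^{M_j}\le e\,\E e^{M_{j-1}}$. For $j=d$ we use Doob's weak inequality instead.
This yields $\PP(M_d>s)\le e^{d-1}e^{-s}\,\E e^{\theta R(a)}$. By Lemma~\ref{hoeff},
the variables $U_\pm(a):=v(a)\sup_{y\in Y,\,y\ge a}\pm R(y)$ therefore satisfy
\begin{equation}\label{Ua}
\PP(U_\pm(a)>u)\le e^{d-1}\exp\Big(-Nu^2\big(\alpha+\tfrac13\ln(1/v(a))\big)\Big).
\end{equation}

Let $h>0$, $x=c\sqrt{d/N}$ and $u=xe^{-h}$. Suppose that $\pm(F_N(y)-v(y))>x$ for some
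$y\in Y$. Then $U_\pm(a)>u$ for all $a\le y$ with $v(a)\ge e^{-h}v(y)$. In the
coordinates $t_j=-\ln a_j$ these $a$ fill a simplex of volume $h^d/d!$. We integrate
\eqref{Ua} over $t\in(0,\infty)^d$ and apply Markov's inequality. This bounds the
probability that $\sup_Y|F_N-v|>x$ by
\[
\frac{2\,d!}{h^d}\,e^{d-1}\Big(\frac3{Nu^2}\Big)^de^{-\alpha Nu^2}
=\frac{2\,d!\,e^{d-1}}{d^d}
\Big(\frac{3e^{2h}}{hc^2}\exp(-\alpha c^2e^{-2h})\Big)^d.
\]
The first factor on the right is at most $e^{d/2}$, by induction from $d=2$. Choose
$2h=z:=1/(\alpha c^2)\le1/4$. The logarithm of the bracket is then
\[
\ln(6\alpha)+z-\frac{e^{-z}}z\le2.33-\frac1z+1+\frac z2+\frac{z^2}6\le3.5-\alpha c^2.
\qedhere
\]
\end{proof}

\section{Corrected Monte Carlo Samples}\label{corr}

For measurable $T\subseteq[0,1)^d$ put $g_T=\1_T-\lambda(T)$. We first approximate all
anchored boxes by one space of moderate dimension.

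\begin{lemma}\label{haar}
Let $1\le k\le d/2$ be an integer. There are orthonormal functions
$\psi_1,\dots,\psi_M$ on $[0,1)^d$ with mean zero, where
$1\le M\le(C\frac dk\ln\frac dk)^k$, such that every $g_{[0,y)}$ has $L^2$-distance at
most $2^{-k/2}$ from their span. All $\psi_i$ are constant on the cells of one
partition into at most $(C^kd)^d$ cubes.
\end{lemma}

\begin{proof}
Let $h_I$ be the $L^2$-normalized Haar function of the dyadic interval
$I\subseteq[0,1)$, and let $c_I(t)=\int_0^th_I$. Then $\sum_Ic_I(t)^2=t(1-t)$. Put
$\tau=k/d$ and
\[
w(I)=\max\{1-\inf I,\tau\}/|I|\ge1.
\]
The intervals of length $2^{-l}$ have the weights $\max\{i,2^l\tau\}$, $i\in[2^l]$.
Hence
\[
1\le A:=\sum_Iw(I)^{-2}\le C\sum_{l\ge0}\min\{1,2^{-l}/\tau\}\le C\ln(1/\tau).
\]
Let $s=1-t$. We have $c_I(t)=0$ unless $t\in I$. If $t\in I$, then
$c_I(t)^2\le\min\{|I|,s^2/|I|\}$ and $w(I)\le1+(s+\tau)/|I|$. Summing geometric series
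gives, with an absolute constant $C_1\ge1$,
\begin{equation}\label{weighted}
\sum_Iw(I)^{1/2}c_I(t)^2\le C\big(s+\sqrt{s(s+\tau)}\,\big)\le C_1(1-t+\tau).
\end{equation}

The functions $\prod_{j\in S}h_{I_j}(x_j)$ with $\emptyset\ne S\subseteq[d]$ form an
orthonormal basis of the functions with mean zero. The corresponding coefficient of
$g_{[0,y)}$ is $\prod_{j\in S}c_{I_j}(y_j)\prod_{j\notin S}y_j$. Put $W=(4eC_1)^2$, and
keep the basis functions with $|S|\le k$ and $\prod_{j\in S}w(I_j)\le W^k$. Their
number is at most
\[
W^{2k}\sum_{i\le k}\binom diA^i\le(eW^2Ad/k)^k,
\]
and they involve only intervals with $|I|\ge\tau W^{-k}$.

The squared coefficients with $|S|>k$ sum to at most
\[
2^{-k-1}\prod_j\big(y_j^2+2y_j(1-y_j)\big)\le2^{-k-1}.
\]
By \eqref{weighted}, the other omitted ones sum to at most
\[
W^{-k/2}C_1^k\prod_j\big(y_j^2+1-y_j+\tau\big)\le W^{-k/2}C_1^ke^k=4^{-k}\le2^{-k-1}.
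\qedhere
\]
\end{proof}

Put $\sigma=2^{-k/2}$ and $G=\{x:\sum_i\psi_i(x)^2\le M/\sigma^2\}$. By Markov's
inequality the complement of $G$ has measure at most $\sigma^2$. Define
\[
\tilde\psi_i=\1_G\psi_i-\int_G\psi_i,\qquad
K(x,x')=\sum_{i=1}^M\tilde\psi_i(x)\tilde\psi_i(x').
\]

\begin{definition}
Let $N_2=\lceil\sigma^2N\rceil$ and $N_1=N-N_2$. Draw $X_1,\dots,X_{N_1}$ independently
and uniformly, and put $\Delta(x)=\sum_{n\le N_1}K(X_n,x)$. Let
$\varrho=1-\Delta/N_2$ if $\sup|\Delta|\le N_2$, and $\varrho=1$ otherwise. Draw the
remaining $N_2$ points independently with density $\varrho$. We call the result a
\emph{corrected Monte Carlo sample of order $k$}.
\end{definition}

Since $\int\Delta=0$, the function $\varrho$ is a probability density with values in
$[0,2]$.

\begin{theorem}\label{upper}
There is an absolute constant $C_0$ such that the following holds. If $N\ge3$,
$1\le k\le d/2$ and
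\begin{equation}\label{admissible}
d\,\Big(C_0\,\frac dk\ln\frac dk\Big)^k\le\frac N{(\ln N)^4},
\end{equation}
then with probability at least $1-e^{-d}$ a corrected Monte Carlo sample $X$ of order
$k$ satisfies
\[
D_N^*(X)\le C\sqrt k\;2^{-k/2}\sqrt{d/N}.
\]
\end{theorem}

\begin{proof}
Put $b=4M/\sigma^2$. By Bessel's inequality $\sum_i(\int_G\psi_i)^2\le1$, so
$\sum_i\tilde\psi_i(x)^2\le b$ for all $x$. Condition \eqref{admissible} gives
$d\le N$, $k\le\ln N$ and
\begin{equation}\label{bsmall}
b\le\frac{\sigma^4N}{C_2\,d(\ln N)^4},
\end{equation}
where $C_2$ is as large as we please if $C_0$ is large.

Let $\Pi$ be the integral operator with kernel $K$. Let $\Pi_0$ be the orthogonal
projection onto the span of the $\psi_i$, let $M_G$ be multiplication by $\1_G$, and
let $Q$ subtract the mean. Then $\Pi=QM_G\Pi_0M_GQ$, so $0\le\Pi\le\mathrm{Id}$. It
follows that $|K|\le b$ and $\|K(\cdot,x)\|_2^2\le K(x,x)\le b$. Consequently
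\[
\|\Pi g_T\|_\infty\le\sqrt b\qquad\text{and}\qquad\|g_T-\Pi g_T\|_2^2\le\lambda(T)
\]
for all $T$. If $T$ is an anchored box, Lemma~\ref{haar} gives also
\[
\|g_T-\Pi g_T\|_2\le\|g_T-M_G\Pi_0M_Gg_T\|_2
\le2\|g_T-M_Gg_T\|_2+\|g_T-\Pi_0g_T\|_2\le3\sigma.
\]

For fixed $x$, Theorem~\ref{bern} with $u=\sigma^4N/(8b)$ shows that
$\PP(|\Delta(x)|>N_2)\le2e^{-u}$. The function $\Delta$ is constant on each of at most
$e^{Cd\ln N}$ cells. By \eqref{bsmall}, the event $\mathcal E=\{\sup|\Delta|\le N_2\}$
therefore fails with probability at most $e^{-d}/2$.

Consider the additive set function
\[
Z(T)=\sum_{n\le N_1}(g_T-\Pi g_T)(X_n)+\sum_{n>N_1}\Big(\1_T(X_n)-\int_T\varrho\Big).
\]
We have $\sum_{n\le N_1}\Pi g_T(X_n)=\int_T\Delta$. On $\mathcal E$ we also have
$N_2\int_T\varrho=N_2\lambda(T)-\int_T\Delta$, and hence
\[
Z(T)=|X\cap T|-N\lambda(T).
\]
Apply Theorem~\ref{bern} to the first sum in $Z(T)$ and, conditionally on the first
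$N_1$ points, to the second. The second has variance at most $4\sigma^2N\lambda(T)$.
We obtain
\begin{equation}\label{tail}
\PP\Big(|Z(T)|>C\big(\sqrt{Nv_Tu}+\sqrt b\,u\big)\Big)\le4e^{-u},
\end{equation}
where we may take $v_T=\lambda(T)$ for every $T$, and $v_T=\sigma^2$ for anchored boxes.

Let $L=\lceil\log_2N\rceil$. For $k\le i\le L$ take a $2^{-i}$-cover $\Gamma_i$ with
$|\Gamma_i|\le e^{Cid}$, by Theorem~\ref{cover}. For $i>k$ and $a\in\Gamma_i$ fix
$a'\in\Gamma_{i-1}$ with $a'\le a$ and $\lambda([0,a)\setminus[0,a'))\le2^{1-i}$. Every
box with corner in $\Gamma_L$ is the disjoint union of a box with corner in $\Gamma_k$
and one such difference set for each $i>k$. Apply \eqref{tail} to all sets of level
$i$, with $u$ a sufficiently large constant multiple of $id$. The total probability
of failure is at most $e^{-d}/2$. If there is no failure and $\mathcal E$ holds, then
\[
ND_N^*(X)\le C\Big(\sqrt{N\sigma^2kd}+\sum_{i>k}\sqrt{N2^{-i}id}+\sqrt b\,dL^2\Big)+1.
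\]
By \eqref{bsmall} the right-hand side is at most $C\sigma\sqrt{kdN}$.
\end{proof}

\section{Lower Bounds for Arbitrary Point Sets}\label{low}

Let $P=\{x_1,\dots,x_N\}\subset[0,1)^d$ and $\eps=D_N^*(P)$. Given
$p_1,\dots,p_d\in[0,1]$, put $S_n=\{i\in[d]:x_{n,i}\ge1-p_i\}$ and
\begin{equation}\label{F}
F(z)=\frac1N\sum_{n=1}^Nz^{S_n}-\prod_{i=1}^d(1-p_i+p_iz_i).
\end{equation}
For $z\in\{0,1\}^d$ this is the signed discrepancy of the box with corner
$(1-p_i+p_iz_i)_i$. Since $F$ is affine in each variable, $|F|\le\eps$ on all of
$[0,1]^d$.

The next lemma is the core of the lower bound for polynomial $N$. It shows that a well
spread family of monomials cannot be canceled by other monomials of bounded total
weight.

\begin{lemma}\label{test}
Let $f(\xi)=\sum_{T\subseteq[d]}\hat f(T)\xi^T$ be real with $\sum_T|\hat f(T)|\le2$.
Let $t\ge1$ and let $\mathcal A$ be a family of transversals of disjoint sets
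$V_0,\dots,V_t\subseteq[d]$ with $\sum_{A\in\mathcal A}\hat f(A)\ge\beta>0$. Let
$\Lambda\ge10^6(4t+4)^{2t}\beta^{-4}$, and suppose that for every $j\in V_0$
\begin{itemize}
\item[\rm(i)] at most $\Lambda^{t+1}$ members of $\mathcal A$ contain $j$;
\item[\rm(ii)] at most $\Lambda^{t-|B|}$ members contain $\{j\}\cup B$, whenever
$\emptyset\ne B\subseteq V_1\cup\dots\cup V_t$.
\end{itemize}
Then $\max_{[-1,1]^d}|f|\ge\beta^2\Lambda^{-(t+1)/2}/120$.
\end{lemma}

\begin{proof}
Set the variables outside the blocks $V_a$ to zero, and take the part of $f$ that is
odd under changing all signs in $V_a$, successively for $a=0,\dots,t$. This does not
increase $\max|f|$ or $\sum|\hat f(T)|$, and it preserves the coefficients of
transversals. So we may assume that every monomial of $f$ meets every block.

Put $\theta=\Lambda^{-1/2}$ and $\delta=\beta/(8e)<1$. Let $\xi_i$,
$i\in V_1\cup\dots\cup V_t$, be independent uniform signs. For $j\in V_0$ put
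\[
P_j=\theta^{t+1}\sum_{A\in\mathcal A,\ j\in A}\xi^{A\setminus\{j\}},\qquad
\xi_j=e^{-1}\sin(\delta P_j).
\]
We claim that for every nonempty $U\subseteq V_0$ and every
$T\subseteq V_1\cup\dots\cup V_t$ that meets each of these $t$ blocks,
\begin{equation}\label{bias}
\Big|\E[\xi^U\xi^T]-e^{-1}\delta\,\theta^{t+1}\1_{\{U\cup T\in\mathcal A\}}\Big|
\le2\delta^2\theta^{t+1}.
\end{equation}
The lemma follows, because \eqref{bias} gives
$\E f(\xi)\ge\theta^{t+1}(\delta\beta/e-4\delta^2)=\theta^{t+1}\beta^2/(16e^2)$.

To prove \eqref{bias}, fix a transversal $T_0\subseteq T$ of $V_1,\dots,V_t$. Write
$P_j=\sum_{B\subseteq T_0}\xi^BQ_{j,B}$, where the $Q_{j,B}$ are polynomials of degree
at most $t$ in the signs outside $T_0$. By (i) and (ii),
\[
\|Q_{j,\emptyset}\|_2\le1,\qquad\|Q_{j,B}\|_2\le\theta^{|B|+1}\quad(B\ne\emptyset),
\qquad Q_{j,T_0}=\theta^{t+1}\1_{\{\{j\}\cup T_0\in\mathcal A\}}.
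\]
Let $u=|U|$ and $\Phi(s)=\prod_{j\in U}e^{-1}\sin(\delta s_j)$, so that
$\xi^U=\Phi((P_j)_{j\in U})$. All partial derivatives of $\Phi$ are bounded by
$e^{-u}$. Expand $\Phi$ by Taylor's formula at $Q:=(Q_{j,\emptyset})_{j\in U}$, with
remainder of order $t+1$. Multiply by $\xi^T$ and take expectations. The term of order
$l\le t$ is a sum of expressions
\[
\frac1{l!}\,\E\Big[\xi^T\,\partial_{j_1}\cdots\partial_{j_l}\Phi(Q)
\prod_{a=1}^l\xi^{B_a}Q_{j_a,B_a}\Big],\qquad j_a\in U,\quad
\emptyset\ne B_a\subseteq T_0.
\]
Averaging over the signs in $T_0$ shows that such an expression vanishes unless the
$B_a$ cover $T_0$. In particular, the term of order $0$ vanishes.

Let $2\le l\le t$. There are at most $u^l2^{tl}$ expressions, and those that survive
have $\sum_a|B_a|\ge t$. For these, H\"older's inequality and
Theorem~\ref{hyper}(a) give
\[
\E\prod_{a=1}^l|Q_{j_a,B_a}|\le l^{tl/2}\theta^{t+l}.
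\]
Since $e^{-u}u^l/l!\le1$, the term of order $l$ is at most $(\Xi\theta)^l\theta^t$ in
absolute value, where $\Xi=(4t+4)^{t/2}$. The same estimate holds for the remainder,
with $l=t+1$, because there $\sum_a|B_a|\ge t$ is automatic. By the assumption on
$\Lambda$, all terms of order at least $2$ together contribute at most
$2\Xi^2\theta^{t+2}\le\delta^2\theta^{t+1}$.

The term of order $1$ equals
\[
\sum_{j\in U}Q_{j,T_0}\,\E\big[\xi^{T\setminus T_0}\partial_j\Phi(Q)\big].
\]
If $u\ge2$, then $|\partial_j\Phi(Q)|\le e^{-u}\delta^2|Q_{j',\emptyset}|$ for any
$j'\in U\setminus\{j\}$. So the term is at most $\delta^2\theta^{t+1}$ in absolute
value, and $U\cup T\notin\mathcal A$. If $U=\{j\}$, then
$\partial_j\Phi(Q)=e^{-1}\delta\cos(\delta Q_{j,\emptyset})$ differs from
$e^{-1}\delta$ by at most $\delta^3$ in $L^1$, and
$\E\xi^{T\setminus T_0}=\1_{\{T=T_0\}}$. This proves \eqref{bias}.
\end{proof}

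\begin{theorem}\label{lowpoly}
If $d$ is sufficiently large and $d\le N\le\exp((\ln d)^{3/2})$, then
\[
D^*(N,d)\ge c^{\,\ln N/\ln d}\sqrt{d/N}.
\]
\end{theorem}

\begin{proof}
\emph{Parameters.} Let $k\ge1$ be minimal with $N/d\le d^{(k+1)/3}$. Then
$k\le3\ln N/\ln d\le3\sqrt{\ln d}$. Put $m=\lfloor d/(k+1)\rfloor$, $b=8^{-k-2}$,
$\beta=16^{-k-2}$ and
\[
\Lambda=\max\Big\{10^6(4k+4)^{2k}\beta^{-4},\ \Big(\frac N{b^2m}\Big)^{1/(k+1)}\Big\}.
\]
The first entry is $d^{o(1)}$ and the second is at most $Cd^{1/3}$. For $k=1$ the first
entry is a constant. For $k\ge2$ the second is at least $d^{2/9}$, by the minimality of
$k$. Hence, for large $d$,
\begin{equation}\label{Lambda}
\Lambda\le\sqrt m\qquad\text{and}\qquad\Lambda^{k+1}\le C^kN/d.
\end{equation}
It suffices to prove $\eps\ge c^k\sqrt{d/N}$, so we may assume $\eps\le\beta$.

Choose disjoint blocks $V_0,\dots,V_k\subseteq[d]$ of size $m$. In \eqref{F} take
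$p_i=1/m$ on the blocks and $p_i=0$ elsewhere. Let $f(\xi)=F((1+\xi)/2)$, so that
$|f|\le\eps$ on $[-1,1]^d$. With $\omega_n=2^{-|S_n|}/N$ we have $\hat f=\mu-\nu$, where
\[
\mu(T)=\sum_{n:\,T\subseteq S_n}\omega_n,\qquad0\le\nu(T)\le(2m)^{-|T|},\qquad
\sum_T\mu(T)=\sum_T\nu(T)=1.
\]

\emph{Good indices.} Evaluate $F$ at the $2^{k+1}$ points that are constant on each
block with value $0$ or $1/2$, and take the alternating sum. This shows that the
indices $n$ for which $S_n$ meets all blocks have total weight $\sum\omega_n$ at least
\[
\Big(\big(1-\tfrac1{2m}\big)^m-\big(1-\tfrac1m\big)^m\Big)^{k+1}-2^{k+1}\eps
\ge\big(\tfrac12-\tfrac1e\big)^{k+1}-b\ge7b.
\]
Discard those with $\omega_n<b/N$. This removes weight at most $b$. The set
$J=\{j\in V_0:\mu(\{j\})>1/(bm)\}$ has at most $bm$ elements. The points with
$S_n\cap J\ne\emptyset$ are those outside an anchored box of volume at least $1-b$, so
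they have weight at most $b+\eps\le2b$. Discard them too, and call the remaining
indices \emph{good}. Their weight is at least $4b$.

\emph{A spread family.} For each good $n$ fix a transversal $A_n\subseteq S_n$ of
$V_0,\dots,V_k$. Let $\omega(T)\le\mu(T)$ be the total weight of the good $n$ with
$T\subseteq A_n$. Then $\omega(\{j\})\le1/(bm)$ for all $j\in V_0$. Call $T$
\emph{heavy} if it meets $V_0$, has at least two elements, and satisfies
\[
\omega(T)\ge\Lambda^{-|T|}/(bm).
\]
Each $A_n$ is heavy, since $\omega_n\ge b/N\ge\Lambda^{-k-1}/(bm)$. Choose a minimal
heavy subset $T_n\subseteq A_n$. By the pigeonhole principle there is a collection of
good indices of weight at least $4b2^{-k}\ge2\beta$ whose sets $T_n$ all meet the same
blocks, say $V_0,\dots,V_t$ with $1\le t\le k$. Let $\mathcal A$ be the family of
these sets.

Each $A_n$ contains at most one member of $\mathcal A$. So a set $T$ lies in at most
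$bm\Lambda^{t+1}\omega(T)$ members. This gives (i) of Lemma~\ref{test}. It gives (ii)
for $|B|<t$, because a proper subset of a member is not heavy. For $|B|\ge t$,
condition (ii) is trivial.

For $A\in\mathcal A$, \eqref{Lambda} gives $\omega(A)\ge m^{-t-1}\ge2\nu(A)$. Therefore
$\sum_{A\in\mathcal A}\hat f(A)\ge\frac12\sum_{A\in\mathcal A}\omega(A)\ge\beta$.
Lemma~\ref{test} and \eqref{Lambda} now yield
\[
\eps\ge\beta^2\Lambda^{-(k+1)/2}/120\ge c^k\sqrt{d/N}.\qedhere
\]
\end{proof}

For larger $N$ we can afford to lose powers of $\ln N$. This permits a different
argument, which gives the exact constant in the exponent.

\begin{theorem}\label{lowsharp}
Let $N\ge3$ and $d$ vary so that $d/\ln N\to\infty$ and $\kappa/\ln\ln N\to\infty$. Then
\[
D^*(N,d)\ge2^{-(1/2+o(1))\kappa}\sqrt{d/N}.
\]
\end{theorem}

\begin{proof}
Fix $q\in(0,1/4)$, and fix $l$ so large that $\rho\ge e^{-q}$ in
Theorem~\ref{hyper}(b). Put $r=2l/(l+1)$, $D=d/\ln N$, $k=\lceil(1+q)\kappa\rceil$ and
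$s=k/(2q)$. The hypotheses imply $k\to\infty$, $k=o(\ln N)$ and $\ln N=e^{o(k)}$. Also
$d=N^{o(1)}$, since $\ln d\le(\ln N)/\kappa+\ln\ln N$. We may assume
$\eps\le\sqrt{d/N}$, so that $\eps d^l=o(1)$.

Split $[d]$ into blocks $V_1,\dots,V_l$ of size $m=\lfloor d/(2l)\rfloor$ and a rest
$W$ with $|W|\ge d/2$. Let $V=\bigcup_aV_a$. In \eqref{F} take $p_i=1/m$ on $V$ and
$p_i=p:=s/|W|=o(1)$ on $W$. For $\xi\in[-1,1]^V$ and $z\in[0,1]^W$ put
$f(\xi,z)=F((1+\xi)/2,z)$. For a transversal $A$ of the blocks let $H_A(z)$ be the
coefficient of $\xi^A$ in $f$. Then $|H_A|\le\eps$ on $[0,1]^W$. All norms below refer
to independent $z_i\in\{0,1\}$ with $\PP(z_i=0)=q$.

\emph{Some $H_A$ is small.} Fix $\xi$ and $z$, and consider the polynomial
\[
g(\tau_1,\dots,\tau_l)=f(\tau_1\xi_{V_1}/2,\dots,\tau_l\xi_{V_l}/2,z).
\]
The coefficients of $f(\cdot,z)$ have absolute sum at most $2$. So deleting the terms
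of total degree greater than $L=\lceil\log_2(2N)\rceil$ changes $g$ by at most
$2^{-L}\le\eps$ on $[-1,1]^l$. Bernstein's polynomial inequality states that
$|h'(0)|\le L\max_{[-1,1]}|h|$ if $\deg h\le L$. Applying it in each variable bounds
the coefficient of $\tau_1\cdots\tau_l$, and gives
\[
\Big|\sum_AH_A(z)\xi^A\Big|\le2(2L)^l\eps=e^{o(k)}\eps.
\]
Apply Theorem~\ref{bh}, raise to the power $r$ and average over $z$. There are $m^l$
transversals and $l/r=(l+1)/2$. Hence some $A$ satisfies
$\|H_A\|_r\le m^{-(l+1)/2}e^{o(k)}\eps$, and by Theorem~\ref{hyper}(b)
\begin{equation}\label{small}
\|H_A^{=k}\|_2\le m^{-(l+1)/2}e^{qk+o(k)}\eps.
\end{equation}

\emph{Every $H_A$ is large.} Let $\mathcal N=\{n:A\subseteq S_n\}$. Inclusion--exclusion
gives $|\mathcal N|\le N(m^{-l}+2^l\eps)\le2Nm^{-l}$. With
$\nu=(2m)^{-l}(1-\frac1{2m})^{l(m-1)}\ge(4m)^{-l}$ we have
\begin{equation}\label{HA}
\frac{H_A(z)}\nu=\sum_{n\in\mathcal N}\omega_nz^{S_n\cap W}-\prod_{i\in W}(1-p+pz_i),
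\qquad\omega_n=\frac{2^{-|S_n\cap V|}}{N\nu}.
\end{equation}
This function is $o(1)$ uniformly on $[0,1]^W$. Let $s_n=|S_n\cap W|$. Setting all
$z_i=e^{-a/s}$ gives $\sum_n\omega_ne^{-as_n/s}=e^{-a}+o(1)$ for $a=0,1,2$. Therefore
\[
\sum_n\omega_n=1+o(1)\qquad\text{and}\qquad\sum_n\omega_n(e^{-s_n/s}-e^{-1})^2=o(1).
\]
So there is a set $\mathcal N'\subseteq\mathcal N$ of weight at least $1/2$ on which
$s_n=(1+o(1))s$ uniformly. By the Cauchy--Schwarz inequality
$\sum_{\mathcal N'}\omega_n^2\ge m^l/(8N)$.

For $|T|=k$, the coefficient of $\chi_T$ in $z^S$ is $q^{k/2}(1-q)^{|S|-k/2}$ if
$T\subseteq S$, and zero otherwise. These numbers are nonnegative, so different points
cannot cancel. The level-$k$ part of the sum in \eqref{HA} thus has squared norm at
least
\begin{equation}\label{diag}
\sum_{n\in\mathcal N'}\omega_n^2\binom{s_n}kq^k(1-q)^{2s_n-k}
\ge\frac{m^l}N\Big(\frac12-q\Big)^ke^{o(k)}.
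\end{equation}
Here we used
\[
\binom{s_n}kq^k\ge\frac{(q(s_n-k))^k}{k!}=\Big(\frac12-q\Big)^ke^{k+o(k)}
\qquad\text{and}\qquad(1-q)^{2s_n-k}\ge e^{-k+o(k)}.
\]
The second inequality follows from $\ln(1-q)\ge-q-q^2$. The level-$k$ part of the
product in \eqref{HA} has squared norm at most
\[
\binom{|W|}kp^{2k}\le\Big(\frac{es^2}{k|W|}\Big)^k\le\Big(\frac2{q^2D}\Big)^k
\le N^{-1-q+o(1)}.
\]
This is negligible against \eqref{diag}, which is at least $N^{-1-o(1)}$. Hence
\[
\|H_A^{=k}\|_2\ge m^{-l/2}N^{-1/2}\big(\tfrac12-q\big)^{k/2}e^{o(k)}.
\]
Comparison with \eqref{small} gives
$\eps\ge(\frac12-q)^{k/2}e^{-qk+o(k)}\sqrt{d/N}$. Since $q$ is arbitrarily small, the
theorem follows.
\end{proof}

\section{The Order of the Smallest Star Discrepancy}\label{order}

We can now state the main result. Recall that $\kappa=\ln N/\ln(2+d/\ln N)$.

\begin{theorem}\label{main}
\begin{itemize}
\item[\rm(a)] There are absolute constants $c,C>0$ such that for all $d\ge1$ and
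$N\ge\max\{d,2\}$,
\[
c\,e^{-C\kappa}\sqrt{\frac dN}\le D^*(N,d)\le C\,e^{-c\kappa}\sqrt{\frac dN}.
\]
\item[\rm(b)] If $d/\ln N\to\infty$ and $\kappa\to\infty$, then
\[
D^*(N,d)\le2^{-(1/2+o(1))\kappa}\sqrt{\frac dN}.
\]
A corrected Monte Carlo sample of suitable order satisfies this bound with probability
at least $1-e^{-d}$. If moreover $\kappa/\ln\ln N\to\infty$, then the reverse
inequality holds as well.
\end{itemize}
\end{theorem}

\begin{corollary}\label{inverse}
There is an absolute constant $\eps_0>0$ such that for every $A>0$ there is $c_A>0$ with
\[
c_A\,d\eps^{-2}\le N^*(\eps,d)\le\lceil2.341\,d\eps^{-2}\rceil
\qquad\text{whenever }d^{-A}\le\eps\le\eps_0.
\]
In contrast, $N^*(\eps,d)=o(d\eps^{-2})$ whenever $\ln(1/\eps)/\ln(2d)\to\infty$.
\end{corollary}

\begin{remark}\label{open}
Theorem~\ref{main} does not determine $D^*(N,d)$ up to a constant factor when $\kappa$
is unbounded. For $\kappa=O(\ln\ln N)$ our lower bound has an unspecified constant in
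the exponent. For $d=O(\ln N)$ both bounds do, and we obtain nothing new for fixed $d$.
Our point sets are random, so Heinrich's problem~\cite{Hei03} of constructing good
point sets explicitly is not touched. Finally, Theorem~\ref{explicit} uses the
structure of Monte Carlo and Latin hypercube samples. We do not claim it for all the
negatively dependent samples covered by \eqref{gh}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
(b) Put $D=d/\ln N$, fix $\eta\in(0,1/2)$, and let $k=\lceil(1-\eta)\kappa\rceil$.
Eventually $2\le d/k\le2D\ln(2+D)$. Therefore
\[
\Big(C_0\frac dk\ln\frac dk\Big)^k\le\exp\big((1+o(1))k\ln(2+D)\big)=N^{1-\eta+o(1)}.
\]
As before, $\kappa\to\infty$ implies $d=N^{o(1)}$. So \eqref{admissible} eventually
holds, and Theorem~\ref{upper} applies. Letting $\eta$ tend to zero slowly gives the
upper bound. The reverse inequality is Theorem~\ref{lowsharp}.

(a) By (b) there is a constant $C_3$ such that $D^*(N,d)\le2^{-\kappa/4}\sqrt{d/N}$
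whenever $\kappa\ge C_3$ and $d\ge C_3\ln N$. If $\kappa$ is bounded, and in particular
if $N$ is bounded, the upper bound follows from Corollary~\ref{const}. There remains
the case that $N$ is large and $d<C_3\ln N$. For $\tilde d=\lceil C_3\ln N\rceil$ we
have $\kappa(N,\tilde d)\ge c\ln N$, so
\[
D^*(N,d)\le D^*(N,\tilde d)\le CN^{-1/2-c}.
\]
This suffices because $\kappa(N,d)\le\log_2N$.

By Theorem~\ref{lowsharp} there is a constant $C_4\ge1$ such that
$D^*(N,d)\ge2^{-\kappa}\sqrt{d/N}$ whenever $N\ge3$, $d\ge C_4\ln N$ and
$\kappa\ge C_4\ln\ln N$. The estimate $D^*(N,d)\ge1/(2N)$ gives the lower bound if $N$
is bounded. It also does so if $d<C_4\ln N$, for then $\kappa\ge c\ln N$. So let $N$ be
large and $d\ge C_4\ln N$. Then $d$ is large and $\kappa\ge\ln N/\ln d$. If
$\ln N\le(\ln d)^{3/2}$, we apply Theorem~\ref{lowpoly}. Otherwise
$\kappa\ge(\ln N)^{1/3}\ge C_4\ln\ln N$, and the estimate from Theorem~\ref{lowsharp}
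applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{inverse}]
The numbers $\kappa(N,N)$, $N\ge2$, are bounded. So Theorem~\ref{main}(a) and
$D^*(1,1)=1/2$ give $D^*(N,d)\ge D^*(N,N)\ge c$ for all $N\le d$. Choose
$\eps_0<\min\{c,1\}$, let $d^{-A}\le\eps\le\eps_0$, and put $N=N^*(\eps,d)$. Then
$N>d\ge2$, and $N\le4d^{1+2A}$ by Corollary~\ref{const}. Hence $\kappa(N,d)$ is bounded
in terms of $A$, and Theorem~\ref{main}(a) gives
$\eps\ge D^*(N,d)\ge\sqrt{c_Ad/N}$.

For the last assertion fix $\gamma>0$ and put $N=\lceil\gamma d\eps^{-2}\rceil$. Then
eventually $N\ge d$, and $\kappa\ge\ln N/\ln(2+2d)\to\infty$. By Theorem~\ref{main}(a),
eventually $D^*(N,d)\le C\gamma^{-1/2}e^{-c\kappa}\eps\le\eps$.
\end{proof}

\end{document}
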